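\documentclass[nosumlimits,twoside]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\sc Example}

\newcommand{\YD}{{}^{H}_{H}\mathcal{YD}}
\newcommand{\Nic}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Cocycle deformations of Nichols algebras]{Cocycle deformations for Radford biproducts of arbitrary Nichols algebras}
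\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a semisimple Hopf algebra over an algebraically closed field $K$ of characteristic $0$, let $V$ be any Yetter-Drinfeld module over $H$, and let $M$ be the space of minimal relations of the Nichols algebra $\Nic(V)$. We determine all $H$-bilinear $2$-cocycles for $\Nic(V)\#H$. The cocycle equation is unobstructed, and its solutions up to gauge equivalence are parametrized by $\Hom_H(M,K)$. If there is no nonzero Yetter-Drinfeld map $M\to V$, then every lifting of $\Nic(V)\#H$ is a cocycle deformation. As examples, we treat the finite-dimensional Nichols algebras of diagonal type and the known ones over indecomposable racks, in every realization over every $H$. The proofs rest on the Hodge theory of the Jantzen filtration of the tensor algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

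Let $H$ be a semisimple Hopf algebra, let $V\in\YD$, and let $A=R\#H$ be the Radford biproduct of the Nichols algebra $R=\Nic(V)$. A lifting of $A$ is a Hopf algebra with coradical $H$ whose associated graded Hopf algebra is $A$. Twisting the multiplication of $A$ by an $H$-bilinear $2$-cocycle produces a lifting, and it is an open question whether all finite-dimensional liftings arise in this way.

Ardizzoni, Beattie and Menini \cite[Theorems 4.10 and 4.11]{ABM} proved, for any splitting datum, that restriction $\gamma\mapsto\gamma_R$ is a bijection $Z^2_H(A,K)\to Z^2_H(R,K)$ and that $A^\gamma=R^{\gamma_R}\#_{\xi_{\gamma_R}}H$. This moves the cocycle equation to $R$ but does not solve it. They found solutions for quantum planes, and they asked when a splitting datum can be made trivial by a cocycle. The link with Hochschild cohomology was studied in \cite{GM}, and a sufficient condition for triviality, the vanishing of a third cohomology group, was given in \cite{AAM}. The main source of cocycles has been the strategy of \cite{A+}. It starts from a presentation of $R$ and requires a proof that certain algebras, the prospective cleft objects, are nonzero. This has been done for principal realizations of finite-dimensional Nichols algebras of diagonal type \cite{AGI}. Over non-abelian groups it has been done example by example, often by computer; see \cite{GIV} and the recent paper \cite{AGu}.

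Here we solve the cocycle equation for all Nichols algebras at once. Write $R=T(V)/I$, and let $M=I/(VI+IV)$ be the space of minimal relations. We show in Theorem \ref{te: main} that $Z^2_H(A,K)$ is an affine space with explicit coordinates, and that
\[
Z^2_H(A,K)/\text{gauge equivalence}\ \longleftrightarrow\ \Hom_H(M,K)=\mathrm{H}^2(R,K)^H
\]
is a bijection. Thus every invariant Hochschild $2$-class comes from a Hopf $2$-cocycle, and every invariant choice of deformation parameters gives a nonzero cleft object. There is no hypothesis on $V$. In particular, $R$ may be infinite-dimensional and its relations need not be known. We deduce in Theorem \ref{te: liftings} that all liftings of $A$ are cocycle deformations whenever
\begin{equation}\label{eq: rigid}
\Hom_{\YD}(M,V)=0 .
\end{equation}
This condition was used in \cite{AKM} to prove that Nichols algebras are rigid as braided bialgebras. It is easy to test, and it cannot be dropped for arbitrary $V$. We do not prove that it holds for every finite-dimensional Nichols algebra, so the question above remains open in general.

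Section \ref{sec: prelim} fixes notation and collects some formulas for cochains. In Section \ref{sec: jantzen} we filter $T(V)$ by the order of vanishing of the quantum symmetrizer, and prove that the associated graded bialgebra is again a Nichols algebra. This is the only step that uses geometry. It combines the description of graded bialgebras by perverse sheaves, due to Kapranov and Schechtman \cite{KS1,KS2}, with the theorem of Beilinson and Bernstein on Jantzen filtrations \cite{BB,DV}. The main theorems are in Section \ref{sec: main}. Their proof is an induction over all Nichols algebras simultaneously, in the spirit of Ran's $T^1$-lifting principle \cite{Ran}. In Section \ref{sec: examples} we verify \eqref{eq: rigid} for diagonal braidings and for racks, and discuss what is left when it is not assumed.

Throughout, $K$ is algebraically closed of characteristic $0$ and $H$ is a semisimple Hopf algebra over $K$.

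\section{Preliminaries}\label{sec: prelim}

We write $\Delta(x)=x_{(1)}\otimes x_{(2)}$ in an ordinary Hopf algebra, $\Delta(x)=x^{(1)}\otimes x^{(2)}$ in a braided one, and $x_{\langle-1\rangle}\otimes x_{\langle0\rangle}$ for a coaction. The Hopf algebra $H$ is finite-dimensional, cosemisimple and involutory, and the category $\YD$ is semisimple. The integral $\Lambda\in H^*$ with $\Lambda(1)=1$ is invariant under the adjoint action.

\subsection{Nichols algebras}

Let $V\in\YD$ be of any dimension, with braiding $c$. Let $T=T(V)$ be the braided tensor algebra and $T^c$ the quantum shuffle algebra. The quantum symmetrizer $\Omega:T\to T^c$ is the bialgebra map which is the identity on $V$. Its kernel $I$ is the largest coideal contained in $T_{\ge2}$, and $R=\Nic(V)=T/I$; see \cite{AS}. We put
\[
A=R\#H,\qquad \cT=T\#H,\qquad \cI=I\#H .
\]
Fix graded Yetter-Drinfeld submodules $Y$ and $M$ of $T$ such that
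\begin{equation}\label{eq: splitting}
T=K\oplus V\oplus Y\oplus I,\qquad I=M\oplus(VI+IV).
\end{equation}
We identify $M$ with $I/(VI+IV)=\mathrm{Tor}_2^R(K,K)$.

\subsection{Cochains and cocycles}

Let $B$ be a connected bialgebra in $\YD$, with augmentation ideal $B^+$ and space of primitives $P(B)$. Let $C^n(B)$ be the space of linear forms on $(B\#H)^{\otimes n}$ which are $H$-bilinear, $H$-balanced, and zero when one of the arguments is $1$. Restriction identifies $C^n(B)$ with $\Hom_H((B^+)^{\otimes n},K)$. This space is closed under the convolution product $*$. We write $1$ for the unit of convolution. Cochains vanish on the coradical, so $1+C^n(B)$ is a group, and $\exp$ and $\log$ are defined. If $B$ is graded, $f_j$ is the component of $f$ in total degree $j$.

Let $m$ be the multiplication of $B\#H$. A \emph{cocycle on} $B$ is an element $\gamma\in1+C^2(B)$ such that
\begin{equation}\label{eq: cocycle}
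(\ve\otimes\gamma)*\gamma(\mathrm{Id}\otimes m)=(\gamma\otimes\ve)*\gamma(m\otimes\mathrm{Id}).
\end{equation}
By \cite[Lemma 4.5]{ABM} these are exactly the elements of $Z^2_H(B\#H,K)$. The deformation $(B\#H)^\gamma$ has multiplication $\gamma*m*\gamma^{-1}$. Two cocycles are \emph{gauge equivalent} if they have the form $\gamma$ and $(f\otimes f)*\gamma*(f^{-1}m)$ with $f\in1+C^1(B)$. For $g\in1+C^1(B)$ and $e\in C^1(B)$, set
\[
\partial g=(g\otimes g)*(g^{-1}m),\qquad
d_\gamma e=e\otimes\ve+\ve\otimes e-\gamma*(em)*\gamma^{-1}.
\]
Then $\partial g$ is a cocycle and $d_\gamma e\in C^2(B)$. The kernel $\Der_\gamma(B)$ of $d_\gamma$ consists of $\ve$-derivations of $(B\#H)^\gamma$ and is closed under commutators. For $\gamma=1$ we write $d$ and $\Der(B)$. Thus $de(x\otimes y)=-e(xy)$ for $x,y\in B^+$.

We also use these notions after extending scalars to $K[t]/(t^k)$, and then say \emph{modulo} $t^k$. In that setting $g$ and $\gamma$ are always congruent to $1$ modulo $t$. A dot denotes $d/dt$.

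\begin{lemma}\label{lem: free}
\begin{itemize}
\item[(i)] Every cocycle on $T$, ordinary or modulo $t^k$, equals $\partial g$ for a unique $g$ which vanishes on $V$.
\item[(ii)] Let $\gamma=\partial g$ modulo $t^{k+1}$, and put $e=\dot g*g^{-1}$. Then $\dot\gamma*\gamma^{-1}=d_\gamma e$ modulo $t^k$.
\item[(iii)] If $\gamma=\partial g$ and $u\in\Der(T)$, then $g*u*g^{-1}\in\Der_\gamma(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $\gamma$ and $\partial g$ agree below order $n$. Here order means degree in the ordinary case, and power of $t$ in the other. By \eqref{eq: cocycle}, their difference $z$ in order $n$ satisfies $z(xy\otimes w)=z(x\otimes yw)$ for $x,y,w\in T^+$. Hence there is a unique $e\in C^1(T)$ with $e(V)=0$ and $de=z$, given by $e(xv)=-z(x\otimes v)$ for $x\in T^+$ and $v\in V$. Adding $e$ to $g$ in order $n$ is the unique way to continue.

(ii) The derivative of $g^{-1}$ is $-g^{-1}*e$. Therefore $\dot\gamma=(e\otimes\ve+\ve\otimes e)*\gamma-\gamma*(em)$.

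(iii) Put $u'=g*u*g^{-1}$. Then
\[
\gamma*(u'm)*\gamma^{-1}=(g\otimes g)*(um)*(g\otimes g)^{-1}=u'\otimes\ve+\ve\otimes u'.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem: commute}
Suppose that $B$ is generated by $P(B)$, and let $\gamma$ be a cocycle on $B$ modulo $t^k$. Then any two elements of $\Der_\gamma(B)$ commute.
\end{lemma}

\begin{proof}
Let $u,u'\in\Der_\gamma(B)$. For $v\in P(B)$ we have $\Delta(v)=v\otimes1+v_{\langle-1\rangle}\otimes v_{\langle0\rangle}$ in $B\#H$. Since cochains vanish on $H$, the commutator $[u,u']\in\Der_\gamma(B)$ vanishes on $P(B)$. If it were nonzero, its lowest nonzero coefficient would lie in $\Der(B)$. That coefficient would vanish on $P(B)+(B^+)^2=B^+$, a contradiction.
\end{proof}

\section{The Jantzen filtration of $T(V)$}\label{sec: jantzen}

Extend scalars to $K[[\hbar]]$ and replace $c$ by $e^\hbar c$. We obtain a bialgebra map $\Omega_\hbar:T_\hbar\to T^c_\hbar$. The ambient category is that of graded objects, with the braiding multiplied by $e^{ab\hbar}$ in bidegree $(a,b)$.

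\begin{definition}
For $k\ge0$, let $J^k\subseteq T$ be the set of reductions modulo $\hbar$ of the elements $x\in T_\hbar$ with $\Omega_\hbar(x)\equiv0\pmod{\hbar^k}$.
\end{definition}

The $J^k$ are graded Yetter-Drinfeld submodules, with $J^0=T$ and $J^1=I$. The braid group module $V^{\otimes n}$ is a direct sum of finite-dimensional submodules. On each of them, $\det\Omega_\hbar$ is a polynomial in $e^\hbar$ with constant term $1$. It is therefore nonzero, and the filtration is finite on each summand.

By the Smith normal form, the filtration defined in the same way by a tensor power of $\Omega_\hbar$ is the tensor product filtration. Since $\Omega_\hbar$ is a bialgebra map, it follows that
\[
J^aJ^b\subseteq J^{a+b},\qquad \Delta(J^k)\subseteq\sum_{a+b=k}J^a\otimes J^b .
\]
Thus $R'=\bigoplus_{k\ge0}J^k/J^{k+1}$ is a connected bialgebra in $\YD$. It is graded both by the degree in $V$ and by $k$, which we call the \emph{Jantzen degree}. Its part of Jantzen degree $0$ is $R$.

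\begin{proposition}\label{pr: jantzen}
\begin{itemize}
\item[(i)] $R'$ is the Nichols algebra of $P(R')$.
\item[(ii)] $J^2\subseteq VI+IV$.
\end{itemize}
\end{proposition}

We first state the results on which the proof depends. In them the ground field is $\CC$.

\subsection{Bialgebras and perverse sheaves}

Let $\mathfrak B_n$ be the linear category whose objects are the compositions $\alpha=(\alpha_1,\dots,\alpha_r)$ of $n$. Its morphisms are generated by formal multiplications, comultiplications and braidings, subject to the axioms of a graded braided bialgebra. A graded braided bialgebra $B$ with $B_0=\CC$ gives a functor
\[
B^{(n)}:\mathfrak B_n\to\mathrm{Vect},\qquad \alpha\mapsto B_{\alpha_1}\otimes\cdots\otimes B_{\alpha_r}.
\]
By the axioms, every morphism is a linear combination of composites in which comultiplications are followed by a braid and then by multiplications. We call this the normal form.

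Stratify $X=\Sym^n(\CC)$ by multiplicities. Let $j:U\to X$ be the open stratum, which is the complement of the zero set of the discriminant $\delta$. Let $i:D\to X$ be the small diagonal.

\smallskip
\noindent(A) \cite[Theorem 1.3]{KS2}. \emph{The category of linear functors from $\mathfrak B_n$ to finite-dimensional vector spaces is equivalent to the category of perverse sheaves on $X$ constructible for this stratification.}

\smallskip
We use two features of the construction of this equivalence \cite{KS1,KS2,KS3}. First, restriction to $U$ corresponds to evaluating a functor $G$ at $\mathbf1=(1,\dots,1)$. The monodromy is the braid group action on $G(\mathbf1)$, twisted by the sign character. Second, the stalk at a divisor of type $\beta$ is computed by a complex made of the spaces $G(\alpha)$ with $\alpha$ refining $\beta$. Hence a functor \emph{concentrated at} $(n)$, meaning that it is zero on all other objects, gives a sheaf supported on $D$.

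\smallskip
\noindent(B) \cite{Go1}, \cite[Theorem 1.1 and Section 1.3]{Go2}. \emph{For objects $W,W_1,\dots,W_n$ of a braided fusion category, the local system $\Hom(W,W_1\otimes\cdots\otimes W_n)$ on the ordered configuration space underlies a polarizable variation of Hodge structure.}

\smallskip
We apply (B) only to $\YD$. When $H$ is a group algebra it is elementary, since the monodromy is then finite.

\smallskip
\noindent(C) \cite{BB}, in the form \cite[Theorem 3.7]{DV}. \emph{Let $\cL$ be a polarizable Hodge module of weight $w$ on $U$. Let $J^kj_!\cL$ be the image in $j_!\cL$ of the kernel of}
\[
j_!\bigl(\cL\,\delta^s[s]/(s^k)\bigr)\longrightarrow j_*\bigl(\cL\,\delta^s[s]/(s^k)\bigr).
\]
\emph{Then $J^kj_!\cL/J^{k+1}j_!\cL$ is pure of weight $w-k$.}

\smallskip
We also use two standard properties of Hodge modules \cite{Sa,DV}. The perverse sheaf underlying a pure Hodge module is semisimple. The functor $f^*$ preserves upper bounds on weights, and $f_*$ preserves lower bounds.

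\subsection{Proof of Proposition \ref{pr: jantzen}}

We will prove (ii) and the following assertion:
\begin{equation}\label{eq: PQ}
P(R')\longrightarrow R'^+/(R'^+)^2\quad\text{is bijective.}
\end{equation}
This implies (i). Indeed, by \eqref{eq: PQ} the map $T(P(R'))\to R'$ is onto, and its kernel is a coideal in tensor degree at least $2$. So there is a surjective bialgebra map $R'\to\Nic(P(R'))$. It is injective on primitives, and hence injective.

Both assertions pass to the directed union of the finite-dimensional direct summands of $V$. They are also unaffected by extension of scalars. We may therefore assume that $\dim V<\infty$ and, after descending to a finitely generated field, that $K=\CC$. Fix $n\ge2$.

\smallskip
\emph{Step 1: the two Jantzen filtrations agree.} Let $E$ be the braid group module $V^{\otimes n}[\hbar]/(\hbar^k)$, with braiding $e^\hbar c$. Under (A), the functor $j_!$ is the left adjoint of evaluation at $\mathbf1$. Thus
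\[
(j_!E)(\alpha)=\Hom_{\mathfrak B_n}(\mathbf1,\alpha)\otimes_{\CC[\mathrm{Br}_n]}E .
\]
By the normal form, multiplication $E\to(j_!E)(\alpha)$ is onto. Its composite with the adjunction map $j_!E\to T_\hbar^{(n)}/\hbar^k$ is multiplication in the tensor algebra, which is bijective. So the adjunction map is an isomorphism. Dually, $(T^c_\hbar)^{(n)}/\hbar^k\cong j_*E$. Since $\Omega_\hbar$ is the identity at $\mathbf1$, it is the canonical map $j_!E\to j_*E$. These identifications are also found in \cite{KS1}.

Let $\cL$ be the perverse sheaf on $U$ given by $V^{\otimes n}$. Each Artin generator winds once around $\delta=0$. Hence $E$ corresponds to $\cL\,\delta^s[s]/(s^k)$, with $\hbar$ a nonzero multiple of $s$. It follows that $J^kj_!\cL$ corresponds to the $k$th term of the tensor product filtration on $T^{(n)}$. In particular,
\[
R'^{(n)}=\bigoplus_kJ^kj_!\cL/J^{k+1}j_!\cL .
\]
By (B), the pullback of $\cL$ to the ordered configuration space underlies a polarizable Hodge module. We may take it to be pure, of weight $w$ say. Its direct image $\cL'$ on $U$ is pure of weight $w$ and contains $\cL$ as a direct summand. The Jantzen filtration is functorial in the local system. So (C), applied to $\cL'$, shows that the functor $R'^{(n)}$ is semisimple.

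\smallskip
\emph{Step 2: proof of \eqref{eq: PQ}.} By the normal form, $P(R')_n$ is the largest subfunctor of $R'^{(n)}$ concentrated at $(n)$. Likewise, $(R'^+/(R'^+)^2)_n$ is the largest quotient concentrated at $(n)$. In a semisimple functor, the first maps isomorphically onto the second. In degree $1$ there is nothing to prove.

\smallskip
\emph{Step 3: proof of (ii).} Write $\mathcal J^k=J^kj_!\cL'$ and $\mathcal N=j_!\cL'/\mathcal J^1$. Thus $\mathcal N$ is pure of weight $w$. Let $b:X\to D$ send a divisor to $n$ times its barycentre. Dilations about the barycentre preserve the stratification and contract $X$ onto $D$. Hence the natural map $b_*\mathcal N\to i^*\mathcal N$ is an isomorphism \cite[Proposition 3.7.5]{KaS}. Its source has weights $\ge w$ and its target has weights $\le w$, so $i^*\mathcal N$ is pure of weight $w$.

Let $\mathcal H$ denote perverse cohomology. Since $i^*j_!=0$, we get that
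\[
\mathcal H^0i^*\mathcal J^1\cong\mathcal H^{-1}i^*\mathcal N
\]
is pure of weight $w-1$. By (C), $\mathcal H^0i^*\mathcal J^2$ has weights $\le w-2$. Its map to $\mathcal H^0i^*\mathcal J^1$ is therefore zero. Any morphism from $\mathcal J^1$ to a perverse sheaf supported on $D$ factors through $i_*\mathcal H^0i^*\mathcal J^1$, and so it kills $\mathcal J^2$. The same then holds for the summand $\cL$.

The functor $J^1j_!\cL=\ker(T^{(n)}\to R^{(n)})$ has value $I_n$ at $(n)$. The images in $I_n$ of its other values span $(VI+IV)_n$. So it has a quotient concentrated at $(n)$ with value $I_n/(VI+IV)_n$. This quotient is supported on $D$, and hence $J^2\cap T_n\subseteq VI+IV$. \qed

\section{Cocycle deformations of $\Nic(V)\#H$}\label{sec: main}

The projections $T\to R$ and $R'\to R$ are bialgebra maps. We use them to regard cochains and cocycles on $R$ as cochains and cocycles on $T$ and on $R'$.

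\begin{definition}
An element $g\in1+C^1(T)$, ordinary or modulo $t^k$, is \emph{admissible} if $\partial g\in1+C^2(R)$.
\end{definition}

By Lemma \ref{lem: free}(i), the cocycles on $R$ are the $\partial g$ with $g$ admissible.

Let $F^n\subseteq C^n(T)$ be the space of cochains which vanish on the term $J^2$ of the tensor product filtration of $T^{\otimes n}$. The \emph{symbol} $\bar e\in C^n(R')$ of $e\in F^n$ is the form induced by $e$ in Jantzen degree $1$, extended by zero in the other Jantzen degrees. The symbol map has kernel $C^n(R)$. Since $H$ is semisimple, its image consists of all cochains of Jantzen degree $1$.

The spaces $J^k\#H$ form a bialgebra filtration of $\cT$ with associated graded $R'\#H$. Hence, for $e\in F^1$, $u\in C^1(R)$ and a cocycle $\gamma$ on $R$, we have $[e,u]\in F^1$, $d_\gamma e\in F^2$ and
\begin{equation}\label{eq: symbol}
\overline{[e,u]}=[\bar e,u],\qquad \overline{d_\gamma e}=d_\gamma\bar e .
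\end{equation}
From $de(x\otimes y)=-e(xy)$ we see that, for $e\in C^1(T)$,
\begin{equation}\label{eq: tangent}
de\in C^2(R)\quad\text{if and only if}\quad e(VI+IV)=0 .
\end{equation}
By Proposition \ref{pr: jantzen}(ii), such an $e$ lies in $F^1$.

For a cocycle $\gamma$ on $R$ modulo $t^k$ and $j\le k$, let $E^j_\gamma$ be the set of cochains $e\in C^1(T)[t]/(t^j)$ such that $d_\gamma e$ has its coefficients in $C^2(R)$. We will prove the following statement by induction on $k$.

\begin{itemize}
\item[$(\mathrm D_k)$] For every $W\in\YD$ and every cocycle $\gamma$ on $\Nic(W)$ modulo $t^k$, reduction modulo $t$ maps $\Der_\gamma(\Nic(W))$ onto $\Der(\Nic(W))$.
\end{itemize}

\begin{lemma}\label{lem: extend}
Assume $(\mathrm D_k)$. Let $\gamma$ be a cocycle on $R$ modulo $t^k$, and let $1\le j\le k$. Then every $e\in E^j_\gamma$ is the reduction of an element of $E^k_\gamma$ whose coefficients lie in $F^1$.
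\end{lemma}

\begin{proof}
Let $e_0$ be the constant term of $e$. Then $de_0\in C^2(R)$, so $e_0\in F^1$. By \eqref{eq: symbol}, $\bar e_0\in\Der(R')$. By Proposition \ref{pr: jantzen}(i) we may apply $(\mathrm D_k)$ to $R'$, and lift $\bar e_0$ to $u\in\Der_\gamma(R')$ modulo $t^k$. Since $\gamma$ has Jantzen degree $0$, the map $d_\gamma$ preserves Jantzen degree. So we may take $u$ of Jantzen degree $1$.

Choose $e'\in F^1[t]/(t^k)$ with constant term $e_0$ and symbol $u$. By \eqref{eq: symbol}, the symbol of $d_\gamma e'$ is zero, so $e'\in E^k_\gamma$. This proves the case $j=1$. For $j>1$ we have $e-e'=te''$ modulo $t^j$, with $e''\in E^{j-1}_\gamma$, and we conclude by induction on $j$.
\end{proof}

\begin{proposition}\label{pr: conjugation}
Let $g$ be admissible modulo $t^k$ and let $u_0\in\Der(R)$. Then $g*u_0*g^{-1}$ has its coefficients in $C^1(R)$. Consequently $(\mathrm D_k)$ holds for all $k$.
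\end{proposition}

\begin{proof}
By Lemma \ref{lem: free}(i) and (iii), the first assertion for a given $k$ and all $V$ implies $(\mathrm D_k)$. Both are trivial for $k=1$. Assume $(\mathrm D_k)$, and let $g$ be admissible modulo $t^{k+1}$. Put
\[
\gamma=\partial g,\qquad e=\dot g*g^{-1},\qquad u=g*u_0*g^{-1}.
\]
By Lemma \ref{lem: free}(ii), $d_\gamma e=\dot\gamma*\gamma^{-1}$ modulo $t^k$, so $e\in E^k_\gamma$. Lemma \ref{lem: extend} with $j=k$ shows that $e$ has its coefficients in $F^1$. By \eqref{eq: symbol}, $\bar e\in\Der_\gamma(R')$ modulo $t^k$. We also have $u\in\Der_\gamma(T)$ and
\[
\dot u=[e,u]\pmod{t^k}.
\]
Suppose that the coefficients of $1,t,\dots,t^{j-1}$ in $u$ lie in $C^1(R)$, where $1\le j\le k$. This is true for $j=1$. Modulo $t^j$ we then have $u\in\Der_\gamma(R)\subseteq\Der_\gamma(R')$. Since $R'$ is generated by primitives, Lemma \ref{lem: commute} gives $[\bar e,u]=0$ modulo $t^j$.

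By \eqref{eq: symbol}, $\dot u$ has its coefficients in $C^1(R)$ modulo $t^j$. As $K$ has characteristic $0$, the coefficient of $t^j$ in $u$ lies in $C^1(R)$. Induction on $j$ completes the proof.
\end{proof}

\begin{corollary}\label{co: unobstructed}
Every admissible element modulo $t^k$ extends to an admissible element modulo $t^{k+1}$.
\end{corollary}

\begin{proof}
The case $k=1$ is trivial, so let $k\ge2$. Let $g$ be admissible modulo $t^k$, and put $\gamma=\partial g$. Then $\dot g*g^{-1}\in E_\gamma^{k-1}$, and by Lemma \ref{lem: extend} it extends to some $e\in E^k_\gamma$.

Let $h$ be the element modulo $t^{k+1}$ determined by $h(0)=1$ and $\dot h=e*h$. Then $h\equiv g$ modulo $t^k$. By Lemma \ref{lem: free}(ii), the derivative of $\partial h$ is $(d_\gamma e)*\gamma$ modulo $t^k$. This has its coefficients in $C^2(R)$, so $h$ is admissible.
\end{proof}

We can now describe all cocycles, using the spaces $Y$ and $M$ of \eqref{eq: splitting}.

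\begin{theorem}\label{te: main}
Let $V$ be any object of $\YD$ and let $A=\Nic(V)\#H$.
\begin{itemize}
\item[(i)] For each $\lambda\in\Hom_H(Y\oplus M,K)$ there is a unique admissible $g_\lambda$ which vanishes on $V$ and equals $\lambda$ on $Y\oplus M$. Its components of degree $\le n$ depend only on those of $\lambda$.
\item[(ii)] The map $\lambda\mapsto\gamma_\lambda=\partial g_\lambda$ is a bijection
\[
\Hom_H(Y\oplus M,K)\longrightarrow Z^2_H(A,K).
\]
\item[(iii)] Each gauge class contains exactly one $\gamma_\lambda$ with $\lambda(Y)=0$. Thus the gauge classes are in bijection with $\Hom_H(M,K)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) For $g\in1+C^1(T)$ put $g(t)=\sum_jg_jt^j$. Then $\partial(g(t))=\sum_j(\partial g)_jt^j$. So $g$ is admissible if and only if $g(t)$ is admissible modulo every power of $t$. Moreover,
\[
(\partial g)_n=dg_n+\Psi_n,
\]
where $\Psi_n$ is homogeneous of degree $n$ and depends only on $g_1,\dots,g_{n-1}$.

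Set $g_1=0$. Let $n\ge2$, and suppose that $g_1,\dots,g_{n-1}$ make $g(t)$ admissible modulo $t^n$. By Corollary \ref{co: unobstructed} there is $e\in C^1(T)$ with $de+\Psi_n\in C^2(R)$. We may replace $e$ by its component of degree $n$. By \eqref{eq: tangent}, the solutions of degree $n$ form an affine space over
\[
\Hom_H(T_n/(VI+IV)_n,K)=\Hom_H(Y_n\oplus M_n,K).
\]
Exactly one of them equals $\lambda$ on $Y_n\oplus M_n$, and we take it as $g_n$.

(ii) This follows from (i) and Lemma \ref{lem: free}(i).

(iii) For $f\in1+C^1(R)$ we have $\partial(f*g)=(f\otimes f)*\partial g*(f^{-1}m)$. Since $V\oplus Y\cong R^+$, induction on the degree shows that for each $g$ there is exactly one such $f$ for which $f*g$ vanishes on $V\oplus Y$. This gives a representative of the required form in each class.

Suppose that $\gamma_\lambda$ and $\gamma_{\lambda'}$ are gauge equivalent and that $\lambda(Y)=\lambda'(Y)=0$. Then $\partial g_{\lambda'}=\partial(f*g_\lambda)$ for some $f$. Hence $\chi=(f*g_\lambda)^{-1}*g_{\lambda'}$ satisfies $\chi m=\chi\otimes\chi$. So $u=\log\chi$ lies in $\Der(T)=\Der(R)$, and is homogeneous of degree $1$. Proposition \ref{pr: conjugation}, applied to $g_\lambda(t)$, shows that every component of $g_\lambda*u*g_\lambda^{-1}$ lies in $C^1(R)$. Therefore
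\[
g_{\lambda'}=f'*g_\lambda,\qquad f'=f*\exp(g_\lambda*u*g_\lambda^{-1})\in1+C^1(R).
\]
The uniqueness just noted gives $f'=1$, and so $\lambda=\lambda'$.
\end{proof}

By \cite[Theorem 4.10]{ABM}, the same parameters describe $Z^2_H(R,K)$. From now on we extend each $\lambda\in\Hom_H(M,K)$ by zero on $Y$, and define
\[
\kappa_\lambda:\cT\to\cT,\qquad \kappa_\lambda(x)=g_\lambda(x_{(1)})\,x_{(2)}\,g_\lambda^{-1}(x_{(3)}).
\]
The formula $\gamma_\lambda=\partial g_\lambda$ says that $\kappa_\lambda$ is a bialgebra isomorphism $\cT^{\gamma_\lambda}\to\cT$. It is $H$-bilinear, it fixes $H$ and $V$, and $\kappa_\lambda(x)-x$ has degree less than that of $x$.

\begin{corollary}\label{co: presentation}
Let $\lambda\in\Hom_H(M,K)$. The Hopf algebra $A^{\gamma_\lambda}$ and the cleft object ${}_{\gamma_\lambda}A$, whose multiplication is $\gamma_\lambda*m$, are given by
\[
A^{\gamma_\lambda}\cong\cT/\bigl(\kappa_\lambda(r):r\in M\bigr),\qquad
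{}_{\gamma_\lambda}A\cong\cT/\bigl(g_\lambda(r_{(1)})r_{(2)}:r\in M\bigr).
\]
If $M$ consists of primitive elements, as it does when $R$ is quadratic, these relations are respectively
\[
r+\lambda(r)1-r_{\langle-1\rangle}\lambda(r_{\langle0\rangle})\qquad\text{and}\qquad r+\lambda(r)1 .
\]
\end{corollary}

\begin{proof}
The space $\cI$ is an ideal in both $\cT^{\gamma_\lambda}$ and ${}_{\gamma_\lambda}\cT$. The twisted products agree with the original one up to terms of lower degree. So, by induction on the degree, $M$ generates $\cI$ in both. Now apply $\kappa_\lambda$ and the algebra isomorphism ${}_{\gamma_\lambda}\cT\to\cT$, $x\mapsto g_\lambda(x_{(1)})x_{(2)}$.
\end{proof}

In the next proof, the analysis of a lifting one degree at a time follows \cite{A+}. Theorem \ref{te: main} supplies the cocycle needed at each step.

\begin{theorem}\label{te: liftings}
Suppose that $\Hom_{\YD}(M,V)=0$. Then every lifting $L$ of $A=\Nic(V)\#H$ is isomorphic to $A^{\gamma_\lambda}$ for some $\lambda\in\Hom_H(M,K)$.
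\end{theorem}

\begin{proof}
By \cite{AMS} there is an $H$-bilinear coalgebra projection $L\to H$. The primitives of its coalgebra of coinvariants form a copy of $V$ in $L$. They define a bialgebra map $\phi:\cT\to L$ which is the identity on $H$, and whose associated graded map is the projection $\cT\to A$; see also \cite[Proposition 2.4]{AV}.

For $\lambda\in\Hom_H(M,K)$, consider the $H$-bilinear bialgebra map
\[
\psi=\phi\,\kappa_\lambda:\cT^{\gamma_\lambda}\to L .
\]
It is enough to choose $\lambda$ so that $\psi(I)=0$. For then $\psi$ induces a filtered map $A^{\gamma_\lambda}\to L$ whose associated graded map is the identity.

By Theorem \ref{te: main}(i), the restriction of $\psi$ to degrees less than $n$ depends only on $\lambda$ in those degrees. Suppose that $\psi(I_j)=0$ for $j<n$, so that $\psi$ kills $\cI$ in degrees less than $n$. Since $\cI$ is a graded coideal,
\begin{equation}\label{eq: skew}
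\Delta\psi(r)=\psi(r)\otimes1+r_{\langle-1\rangle}\otimes\psi(r_{\langle0\rangle})\qquad\text{for }r\in I_n .
\end{equation}
For $v\in V$ and $r\in I_{n-1}$, the difference between $vr$ and the twisted product of $v$ and $r$ lies in $\cI$ and has degree less than $n$. Hence $\psi(vr)=\psi(v)\psi(r)=0$, and similarly $\psi(rv)=0$. Thus $\psi|_{I_n}$ factors through $M_n$.

By \eqref{eq: skew}, $\psi(r)$ lies in the term $L_1$ of the coradical filtration. Its class $\mu(r)\in L_1/L_0=V\#H$ satisfies \eqref{eq: skew} in $A$. Applying the projection $A\to H$ to the second tensorand shows that $\mu(r)\in V$. Applying it to the first shows that $\mu$ is colinear. It is also $H$-linear, because $\psi$ is $H$-bilinear. So $\mu:M_n\to V$ is a morphism in $\YD$, and it vanishes by hypothesis.

We now have $\psi(I_n)\subseteq H$. Put $\nu=\Lambda\psi|_{I_n}$, which is $H$-linear because $\Lambda$ is ad-invariant. Applying $\mathrm{Id}\otimes\Lambda$ to \eqref{eq: skew} gives
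\[
\psi(r)=\nu(r)1-r_{\langle-1\rangle}\nu(r_{\langle0\rangle}).
\]
Replace $\lambda$ by $\lambda-\nu$ on $M_n$. This does not change $g_\lambda$ in degrees less than $n$. By \eqref{eq: tangent}, it changes $g_\lambda$ by $-\nu$ on all of $I_n$. So, for $r\in I_n$, it changes $\kappa_\lambda(r)$ by $-\nu(r)1+r_{\langle-1\rangle}\nu(r_{\langle0\rangle})$. The new map $\psi$ therefore kills $I_j$ for all $j\le n$, and induction on $n$ defines $\lambda$.
\end{proof}

For these liftings the question of \cite[Section 5.3]{ABM} has a positive answer. Give $L\cong A^{\gamma_\lambda}$ the projection onto $H$ that comes from $A$. Then twisting by $\gamma_\lambda^{-1}$ makes this splitting datum trivial.

\section{Cocycle twists for finite-dimensional Nichols algebras}\label{sec: examples}

\subsection{Braidings of diagonal type}

For the quantum planes of \cite[Section 5.1]{ABM}, the space $M$ is spanned by $x_1^r$, $x_2^r$ and $x_2x_1-qx_1x_2$. The three parameters of Theorem \ref{te: main}(iii) correspond to the scalars $a_1,a_2,a$ found there. The following result was proved in \cite{AGI} for principal realizations.

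\begin{corollary}
Let $V\in\YD$ be such that its braiding is of diagonal type and $\dim\Nic(V)<\infty$. Then every lifting of $\Nic(V)\#H$ is a cocycle deformation, whether or not the realization is principal.
\end{corollary}

\begin{proof}
Choose a basis $x_1,\dots,x_l$ with $c(x_i\otimes x_j)=q_{ij}x_j\otimes x_i$. Extend $(q_{ij})$ to a bicharacter of $\mathbb Z^l$, with standard basis $\alpha_1,\dots,\alpha_l$. The space $I/(VI+IV)$ is $\mathbb Z^l$-graded, and a morphism $\mu$ from it to $V$ commutes with the braidings with $V$. Suppose that $r$ has degree $\beta$ and that $\mu(r)$ has a nonzero coefficient at $x_k$. Then
\[
q(\beta,\alpha_j)=q_{kj}\quad\text{and}\quad q(\alpha_j,\beta)=q_{jk}\qquad\text{for all }j .
\]
Consider the principal realization of $(V,c)$ over the quotient of $\mathbb Z^l$ by the left radical of the bicharacter. In it, $r$ has the same group degree and the same character as $x_k$. By \cite[Section 6]{AKM}, no defining relation of a finite-dimensional Nichols algebra of diagonal type has this property. So \eqref{eq: rigid} holds.
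\end{proof}

\subsection{Simple modules and racks}

For $W\in\YD$ put $\theta_W(w)=w_{\langle-1\rangle}\cdot w_{\langle0\rangle}$. Since $H$ is involutory, this is the ribbon twist of $\YD$. It is a natural automorphism, and $\theta_{W\otimes W'}=c^2(\theta_W\otimes\theta_{W'})$. If $V$ is simple, then $\theta_V$ is a scalar.

\begin{corollary}\label{co: twist}
Suppose that $\theta_V=q\,\mathrm{Id}$, and that $I$ is generated by homogeneous elements whose degrees $n$ all satisfy $q^{n-1}\ne1$. Then every lifting of $\Nic(V)\#H$ is a cocycle deformation. In particular, this holds if $q\neq1$ and $\Nic(V)$ is quadratic.
\end{corollary}

\begin{proof}
Let $S$ be the antipode of $T$. Both $S^2$ and $\theta_T$ satisfy $Fm=m(F\otimes F)c^2$, and $S^2$ is the identity on $V$. Hence $\theta_T=q^nS^2$ on $T_n$.

For $r\in I$ we have $\Delta(r)-r\otimes1-1\otimes r\in I\otimes T^++T^+\otimes I$. The antipode axiom then gives $S(r)+r\in VI+IV$. So $S^2$ induces the identity on $M$, and $\theta_{M_n}=q^n\mathrm{Id}$. A nonzero morphism $M_n\to V$ would force $q^n=q$. Now apply Theorem \ref{te: liftings}.
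\end{proof}

The map $\theta_V$ is the partial trace of $c$, so it does not depend on the realization. For a braiding $c(x\otimes y)=q_{xy}(x\triangleright y)\otimes x$ on a quandle, it is given by $\theta_V(x)=q_{xx}x$.

\begin{example}\label{ex: racks}
The known finite-dimensional Nichols algebras over indecomposable racks with more than one element are listed below. For their presentations see \cite{AG,GHV,HLV,GIV}.
\[
\begin{array}{l|c|c|c}
\text{rack}&\dim\Nic(V)&\text{order of }q&\text{degrees of relations}\\ \hline
\text{transpositions in }S_3,\ S_4,\ S_5&12,\ 576,\ 8294400&2&2\\
4\text{-cycles in }S_4&576&2&2\\
\text{tetrahedron}&72&2&2,\ 6\\
\text{tetrahedron}&5184&3&2,\ 3,\ 6\\
\mathrm{Aff}(5,2),\ \mathrm{Aff}(5,3)&1280&2&2,\ 4\\
\mathrm{Aff}(7,3),\ \mathrm{Aff}(7,5)&326592&2&2,\ 6
\end{array}
\]
Corollary \ref{co: twist} applies to every row. Thus, for any realization of one of these braidings over any semisimple $H$, the liftings are exactly the Hopf algebras $A^{\gamma_\lambda}$ of Corollary \ref{co: presentation}. This includes the pointed liftings for the two racks of order $7$, which were not settled in \cite{GIV}.
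\end{example}

\subsection{Remarks on the hypotheses}

Theorem \ref{te: main} does not extend to arbitrary connected graded Hopf algebras. Take $H=K$ and the algebra of regular functions on the Heisenberg group, whose Lie algebra has basis $x,y,[x,y]$. The Hochschild cocycle $x\wedge y$ does not satisfy the classical Yang-Baxter equation. So it does not extend to a Hopf cocycle modulo $t^3$.

Nor can \eqref{eq: rigid} be omitted from Theorem \ref{te: liftings}. For a non-abelian Lie algebra $\mathfrak g$, the enveloping algebra $U(\mathfrak g)$ is a lifting of $\Nic(\mathfrak g)=S(\mathfrak g)$. But a cocommutative Hopf algebra is unchanged by cocycle deformation.

The next proposition excludes the finite-dimensional analogues of semisimple Lie algebras.

\begin{proposition}\label{pr: local}
If $B$ is a finite-dimensional connected Hopf algebra in $\YD$, then $B^+$ is nilpotent.
\end{proposition}

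\begin{proof}
Let $\tau(r)$ be the trace of left multiplication by $r$ on $B$. The algebra $B$ is a module algebra over an involutory Hopf algebra, namely $H^*$ with the appropriate coproduct. By cyclicity of the trace, $\tau$ is invariant, that is, $r_{\langle-1\rangle}\tau(r_{\langle0\rangle})=\tau(r)1$.

Let $r$ act on the braided tensor product algebra $B\otimes B$ through $\Delta$. The trace of this action is
\[
\Tr\bigl(x\mapsto r^{(1)}(r^{(2)}_{\langle-1\rangle}\cdot x)\bigr)\,\tau(r^{(2)}_{\langle0\rangle})=\tau(r^{(1)})\tau(r^{(2)}).
\]
The bijection $x\otimes y\mapsto x^{(1)}\otimes x^{(2)}y$ shows that this module is free of rank $\dim B$. Hence $\tau*\tau=(\dim B)\tau$.

Since $B$ is connected and $\tau(1)=\dim B\ne0$, the form $\tau$ is convolution invertible. Thus $\tau=(\dim B)\ve$. All positive powers of an element of $B^+$ have trace zero, so $B^+$ is nil and hence nilpotent.
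\end{proof}

Meir \cite{Me} proved that a finite-dimensional Nichols algebra of a simple object is rigid among connected Hopf algebras with nilpotent augmentation ideal. Proposition \ref{pr: local} makes the nilpotency automatic, and gives the following statement without assuming \eqref{eq: rigid}.

\begin{corollary}\label{co: simple}
Let $V$ be simple with $\dim\Nic(V)<\infty$, and let $L$ be a lifting of $\Nic(V)\#H$. Then $L$ is a deformation of $\Nic(V)\#H$ by an $H$-bilinear cocycle if and only if some splitting datum $(L,H,\pi,\sigma)$ becomes trivial after twisting by an $H$-bilinear cocycle.
\end{corollary}

\begin{proof}
Necessity is clear. Conversely, suppose that $L^\omega=B\#H$. By \cite[Lemma 4.6]{ABM}, $B$ is connected, $P(B)=V$ and $\dim B=\dim\Nic(V)$. The graded Hopf algebra associated to the coradical filtration of $B$ contains $\Nic(V)$, and so it equals $\Nic(V)$. Hence $V$ generates $B$.

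By Proposition \ref{pr: local}, $V\not\subseteq(B^+)^2$. Since $V$ is simple, $V\cap(B^+)^2=0$. The kernel of $T\to B$ is therefore a coideal in $T_{\ge2}$, and so it lies in $I$. By dimension it equals $I$. Thus $L=(\Nic(V)\#H)^{\omega^{-1}}$.
\end{proof}

We do not know whether a finite-dimensional Nichols algebra in $\YD$ can violate \eqref{eq: rigid}. If none does, Theorem \ref{te: liftings} shows that all finite-dimensional liftings of Nichols algebras over semisimple Hopf algebras are cocycle deformations.

\begin{thebibliography}{AAM}

\bibitem[A+]{A+} N. Andruskiewitsch, I. Angiono, A. Garc\'ia Iglesias, A. Masuoka and C. Vay, \emph{Lifting via cocycle deformation}, J. Pure Appl. Algebra 218 (2014), 684--703.

\bibitem[AG]{AG} N. Andruskiewitsch and M. Gra\~na, \emph{From racks to pointed Hopf algebras}, Adv. Math. 178 (2003).

\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, \emph{Pointed Hopf algebras}, in: New Directions in Hopf Algebras, MSRI Publ. 43, 2002.

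\bibitem[AV]{AV} N. Andruskiewitsch and C. Vay, \emph{Finite dimensional Hopf algebras over the dual group algebra of the symmetric group in three letters}, Comm. Algebra 39 (2011).

\bibitem[AAM]{AAM} I. Angiono, A. Ardizzoni and C. Menini, \emph{Cohomology and coquasi-bialgebras in the category of Yetter-Drinfeld modules}, arXiv:1509.04844.

\bibitem[AGI]{AGI} I. Angiono and A. Garc\'ia Iglesias, \emph{Liftings of Nichols algebras of diagonal type II. All liftings are cocycle deformations}, arXiv:1605.03113.

\bibitem[AGu]{AGu} I. Angiono and O. S. Guti\'errez, \emph{Pointed Hopf algebras over non-abelian groups with decomposable braidings, II}, arXiv:2612.06253.

\bibitem[AKM]{AKM} I. Angiono, M. Kochetov and M. Mastnak, \emph{On rigidity of Nichols algebras}, arXiv:1412.2147.

\bibitem[ABM]{ABM} A. Ardizzoni, M. Beattie and C. Menini, \emph{Cocycle deformations for Hopf algebras with a coalgebra projection}, J. Algebra 324 (2010).

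\bibitem[AMS]{AMS} A. Ardizzoni, C. Menini and D. \c{S}tefan, \emph{A monoidal approach to splitting morphisms of bialgebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[BB]{BB} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16, Part 1 (1993).

\bibitem[DV]{DV} D. Davis and K. Vilonen, \emph{Unitary representations of real groups and localization theory for Hodge modules}, arXiv:2309.13215.

\bibitem[GIV]{GIV} A. Garc\'ia Iglesias and C. Vay, \emph{Finite-dimensional pointed or copointed Hopf algebras over affine racks}, arXiv:1210.6396.

\bibitem[Go1]{Go1} P. Godfard, \emph{Hodge structures on conformal blocks}, arXiv:2406.07459, second version.

\bibitem[Go2]{Go2} P. Godfard, \emph{Semisimplicity of conformal blocks}, arXiv:2507.06318.

\bibitem[GHV]{GHV} M. Gra\~na, I. Heckenberger and L. Vendramin, \emph{Nichols algebras of group type with many quadratic relations}, Adv. Math. 227 (2011).

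\bibitem[GM]{GM} L. Grunenfelder and M. Mastnak, \emph{Pointed and copointed Hopf algebras as cocycle deformations}, preprint, 2007.

\bibitem[HLV]{HLV} I. Heckenberger, A. Lochmann and L. Vendramin, \emph{Braided racks, Hurwitz actions and Nichols algebras with many cubic relations}, Transform. Groups 17 (2012).

\bibitem[KS1]{KS1} M. Kapranov and V. Schechtman, \emph{Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. 16 (2020).

\bibitem[KS2]{KS2} M. Kapranov and V. Schechtman, \emph{PROBs and perverse sheaves I. Symmetric products}, arXiv:2102.13321.

\bibitem[KS3]{KS3} M. Kapranov and V. Schechtman, \emph{Parabolic induction and perverse sheaves on $W\backslash\mathfrak h$}, Adv. Math. (2022).

\bibitem[KaS]{KaS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem[Me]{Me} E. Meir, \emph{Geometric perspective on Nichols algebras}, arXiv:1907.11490.

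\bibitem[Ran]{Ran} Z. Ran, \emph{Deformations of manifolds with torsion or negative canonical bundle}, J. Algebraic Geom. 1 (1992).

\bibitem[Sa]{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\end{thebibliography}

\end{document}
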